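# KPZ Universality for Ballistic Deposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that standard continuous-time ballistic deposition on $\mathbb Z$ converges to the directed landscape. From the flat surface, the height has GOE Tracy–Widom fluctuations, and its variance is regularly varying with index $2/3$. The proof compares two operations on the dual process: inserting empty columns at a competition interface, and inserting a random step there. At large scales their effects are proportional. This forces every scaling limit to preserve Brownian motion, and we show that this property identifies the limit.

## 1. Introduction

Ballistic deposition goes back to Vold [31]. In the lattice model each $x\in\mathbb Z$ carries an independent rate-one Poisson clock. When the clock at $x$ rings, the height there becomes
$$f(t,x)=\max\{f(t^-,x)+1,\ f(t^-,x-1),\ f(t^-,x+1)\}.$$
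Unless stated otherwise, $f(0,\cdot)=0$. Since [16, 20], the model has been the usual example of a surface that should lie in the KPZ class but has no known exact solution [11].

Seppäläinen [29] proved a hydrodynamic limit. In particular, $f(t,0)/t$ converges to a constant $v$. Penrose and Yukich [27] proved central limit theorems at fixed time, Penrose [26] showed that $\operatorname{Var}f(t,0)\ge c\log t$, and Chatterjee [8] constructed a stationary measure. The best upper bound known to us is Sudijono's $\operatorname{Var}f(t,0)\le Ct$ [30].

More is known for variants: a bound of order $t/\log t$ for a Gaussian version [9], scaling limits for heavy-tailed blocks [10], and GUE fluctuations near the axis for one-sided sticking [17]. For related percolation models, recent work gives power savings in the variance under rotational invariance [4, 6] and differentiability of the limit shape [19, 25].

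The central conjecture is that the variance grows like $t^{2/3}$ and that the limit is the one found in solvable models. We prove this. Let $f(y,s;x,t)$ be the height at $x$ at time $t$ when the surface at time $s$ equals $0$ at $y$ and $-\infty$ elsewhere. Let $\mathcal D$ be the directed landscape [12].

**Theorem 1.** *There are functions $a(T)$ and $b(T)$, regularly varying with indices $1/3$ and $2/3$, such that the following hold as $T\to\infty$.*

*(i) In law, uniformly on compact subsets of $\{s<t\}$,*
$$\frac{f(\lfloor b(T)y\rfloor,Ts;\lfloor b(T)x\rfloor,Tt)-vT(t-s)}{a(T)}\longrightarrow \mathcal D(y,s;x,t).$$

*(ii) For the flat surface, $(f(Tt,\lfloor b(T)x\rfloor)-vTt)/a(T)$ converges in finite-dimensional distributions to the KPZ fixed point $\sup_y\mathcal D(y,0;x,t)$. In particular,*
$$\mathbb P\big(f(T,0)\le vT+a(T)r\big)\longrightarrow F_{\rm GOE}(4^{1/3}r).$$
*All moments converge. Hence $\operatorname{Var}f(T,0)$ is regularly varying with index $2/3$, and*
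$$\operatorname{Var}f(T,0)=T^{2/3+o(1)}.$$

Part (i) contains GUE fluctuations for the cluster grown from a seed. We do not prove that the slowly varying factor $a(T)/T^{1/3}$ converges.

Here is the strategy. In the dual process, grow two competing clusters and record the maximal height. Inserting empty columns between the clusters increases the expected maximum, and so does raising one cluster by a symmetric random step. Both gains are collected where an optimal path meets the interface. We show that the ratio of the two gains forgets the macroscopic configuration. This gives a heat equation for the height increments, so they are Brownian.

Sections 3–6 provide the estimates needed for this comparison, without assuming any curvature or exponent. At first they are available only below certain record scales. Section 7 makes the comparison. Section 8 deduces that record scales have bounded gaps and that every subsequential limit preserves Brownian motion. Section 9 identifies the limit.

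Several ingredients have precedents.

- Column insertion adapts Liggett's spacing lemma for the contact process [22, Theorem VI.1.9]. Gu and Quastel [18] derive Brownian invariance for the KPZ equation from a related integration by parts.
- The ratio limit is in the spirit of Kesten's incipient infinite cluster [21].
- Lemma 2.1 uses the idea of Aldous [2] on which [30] is based. We compare means with limits as Alexander does [3].
- Record scales appear in [6], and the choice of box width by crossing probabilities appears in [15].
- We also use ideas on tortuosity [1], local wandering and variance lower bounds [24], and counting disjoint geodesics [5].
- Section 9 is a Lindeberg exchange, as in [14, 28]. A different characterization of the stationary fixed point is in [32].

## 2. Preliminaries

Constants $c,C$ may change from line to line. A quantity is *negligible in $\Lambda$* if it is $O(\Lambda^{-M})$ for every $M$.

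We use Penrose's path representation [26, 30]. A *path* may move only when the clock at its current site rings. It then either jumps to a neighbor, or stays and *collects* the ring. Its *weight* $|\pi|$ is the number of collected rings minus $v$ times its duration. Let $w(x,s;y,t)$ be the largest weight of a path from $(x,s)$ to $(y,t)$. A maximizer is a *geodesic*. Reversing the clocks identifies $w(x,s;y,t)$ with $f(y,-t;x,-s)-v(t-s)$. The truncation $w^\flat=w\vee(-v(t-s))$ differs from $w$ only when no path exists.

Paths cannot change order without meeting. Hence, between two fixed times,
$$w(x;y)+w(x';y')\ge w(x;y')+w(x';y)\qquad(x\le x',\ y\le y').\tag{2.1}$$
The rightmost path from a point is a rate-one Poisson process. The probability that some path from a given point meets $k$ rings in time $t$ is at most $e^{3et-k}$ [30, Section 3].

A *slab* $L$ is the matrix $w(\cdot,s;\cdot,t)$. We write
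$$AL(y)=\max_x\{A(x)+L(x,y)\},\qquad Lb(x)=\max_y\{L(x,y)+b(y)\},\qquad \langle A,b\rangle=\max(A+b).$$
The time for which a profile has been evolved, in either direction, is its *age*.

Put $F_p(t)=\max_y\{w(0,0;y,t)+py\}$, so that $F_0(t)$ has the law of $f(t,0)-vt$. By superadditivity,
$$D(p):=\lim_t \mathbb EF_p(t)/t=\sup_t\mathbb EF_p(t)/t.$$
The function $D$ is convex and even, and $D(0)=0$.

Cut $\mathbb Z$ into cells of equal length. Let $Y_i$ be the maximum of $w(x,0;y,t)+p(y-x)$ over $x$ in cell $0$ and $y$ in cell $i$. Summing over sequences of cells gives
$$\lambda D(p)t\le\log\sum_i\mathbb Ee^{\lambda Y_i},\qquad\lambda>0.\tag{2.2}$$

**Lemma 2.1 (Concentration).** *Let $n\le N$ and $r$ be positive integers. Let $L_1,\dots,L_N$ be i.i.d. matrices indexed by an interval of $\mathbb Z$. Suppose that $L_i\le\Lambda$, that $L_i(x,y)\ge-\Lambda$ for $|x-y|\le r$, and that $L_i(x,y)=-\infty$ for $|x-y|>nr$. Then $F=\max(AL_1\cdots L_N)$ satisfies*
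$$\mathbb P\big(|F-\mathbb EF|\ge\lambda\Lambda\sqrt{nN}\big)\le2e^{-c\lambda},\qquad\lambda\ge1.$$

*Proof.* Let $\Phi_m(A)=\mathbb E\max(AL_1\cdots L_m)$. Then $|\Phi_{m+1}-\Phi_m|\le\Lambda$. For independent copies $L_i'$,
$$A-\Lambda\le AL\le AL'_1\cdots L'_n+(n+1)\Lambda.$$
Therefore $-2\Lambda\le\Phi_m(AL)-\Phi_{m+1}(A)\le(2n+2)\Lambda$. These differences are the martingale increments of $F$, so their conditional variances are at most $8n\Lambda^2$. Apply Bernstein's inequality for martingales. ∎

Now evolve two profiles $A_1,A_2$ with the same clocks. Initially their supports are finite, with that of $A_1$ to the left of that of $A_2$. By (2.1), $\Delta=A_2-A_1$ is nondecreasing in space.

For an *offset* $\xi$, put $A=A_1\vee(A_2-\xi)$. Label a site in the support of $A$ *left* if $\Delta\le\xi$, and *right* otherwise. The *cut* $\zeta$ is the first right site, or the site after the last left site if there is no right site. The labelled profile determines its own evolution, with ties going to the left label.

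Let $I_rA$ be obtained by moving all right sites $r$ steps to the right, leaving $-\infty$ in between. Let $J_eA$ be obtained by adding $e$ at all right sites.

**Lemma 2.2 (Insertion).** *For every slab $L$, we have $(J_eA)L\ge J_e(AL)$. Given $A$, an independent slab $L$ can be coupled with a slab $\hat L$ of the same law so that $(I_rA)\hat L\ge I_r(AL)$.*

*If either inequality is strict after pairing with a profile $b$, then an optimal path for the larger side reaches, in the original coordinates, a site with the opposite label.*

*Proof.* An $A_1$-geodesic to a left site visits only left sites, and an $A_2$-geodesic to a right site visits only right sites. This proves the first inequality.

To build $\hat L$, keep each ring $(x,s)$ with $x<\zeta(s^-)$, move the other rings by $r$, and put fresh clocks on the $r$ sites in between. This rule is predictable, so the new clocks are Poisson. The geodesics just described remain available, shifted by $0$ or $r$. Conversely, a path that never reaches the opposite label also contributes to the smaller side. ∎

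## 3. Two Microscopic Estimates

**Proposition 3.1.** *For large $t$ and $1\le r\le t/4$,*
$$1+\mathbb E F_0(t)_+^2+\max_{|y|\le r}\mathbb E\,w^\flat(0,0;y,t)_-^2\ \ge\ r/\log^Ct .$$

*Proof.* We may assume that $\rho:=r^{-1}\log^2t\le1/10$. We discard events negligible in $t$.

Let $b_0$ have i.i.d. entries. With probability $\rho$ a site is *marked*, and its entry is geometric with mean $\log^2t$. Otherwise its entry is $-\lfloor t\rfloor^2$. Let $b_u$ be the evolution of $b_0$ to age $u$, and put $V(x)=\mathbb E(b_t(x)-b_t(0))^2$. Comparing with the nearest marked site shows that $V(x)$ is at most $\log^Ct$ times the left side of the claim.

Start $A_1,A_2$ from point masses at $0$ and $x\ge1$. Set
$$\Phi_e(s)=\mathbb E\langle J_eI_1A_s,b_{t-s}\rangle,\qquad \Gamma_e=\sum_{\xi\in\mathbb Z}\big(\Phi_e(0)-\Phi_e(t)\big)\ge0 .$$
Since $b_0$ is i.i.d., $I_1$ may be removed at time $t$. Thus $\Gamma_0=(V(x+1)-V(x))/2$. Also, $\Gamma_1+\Gamma_{-1}-2\Gamma_0$ equals $1$ minus the expected number of $\xi$ for which both labels attain $\langle A_t,b_0\rangle$.

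There is at most one such $\xi$. There is none if the rightmost optimal endpoints for $0$ and $x$ coincide. These endpoints are monotone in $x$, translation covariant, and marked. By mass transport they differ with probability at most $\rho x+o(1)$. Hence $\Gamma_1+\Gamma_{-1}\ge1/3$ for $x\le1/(2\rho)$.

It remains to prove that $\Gamma_{\pm1}\le(\log^Ct)\Gamma_0+o(1)$, since we may then sum over $x$.

A ring commutes with $J_eI_1$ unless it occurs at one of two adjacent sites with different labels. In that case, applying $I_1$ first produces one extra finite entry $\alpha$, at the empty site $y$ of $I_1A$. Here $A$ is the profile after the ring. Put
$$g=\alpha+b_{t-s}(y)-\langle I_1A,b_{t-s}\rangle\in\mathbb Z.$$
This ring contributes $\mathbb Eg_+$ to $-\Phi_0'(s)$, and at most $\mathbb Eg_++\mathbb P(g\ge0)$ to $-\Phi'_{\pm1}(s)$. So it is enough to show that $\mathbb P(g\ge0)\le(\log^Ct)\,\mathbb P(g\ge1)$, up to a negligible error. We condition on $A$ and raise $b_{t-s}(y)$ without raising any other entry.

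Suppose $s\le t-1$. Condition on the nearest columns beyond $y\pm1$ that have no ring in $(s,s+1)$. Condition also on the sites and order of the rings between them in that period, and on all other rings. This determines $b_{t-s}$. There are at most $\log^2t$ rings between the two columns. So with conditional probability at least $1/2$, none occurs before $s+\log^{-3}t$. Adding a ring at $y$ before that time has the desired effect, and costs a factor $\log^3t$ by the Mecke formula.

Suppose $s>t-1$. On $\{g\ge0\}$, an optimal path from $y$ meets at most $\log^2t$ rings and ends at a marked site $y'$. Delete the rings at $y,y\pm1$ after time $s$. Replace $b_0(y)$ by $b_0(y')+1$ plus the number of rings that path collected. Unmark $y'$ if $y'\neq y$. This has the desired effect and costs at most a factor $\log^Ct$. ∎

**Proposition 3.2.** *For each $\kappa>0$ and $p\in\{0,\pm1\}$,*
$$\mathbb P\big(|F_p(t)-D(p)t|>t^{1/2+\kappa}\big)\le Ce^{-t^c}.\tag{3.1}$$
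*Moreover, $D(1)<1$.*

*Proof.* Use slabs whose duration is a small power of $t$. Restrict them to $[-t^2,t^2]$ and condition each on the hypotheses of Lemma 2.1. This gives concentration around the mean at scale $t^{1/2+\kappa}$. For integer $t$, a union bound then gives
$$t^{-2}\mathbb EF_p(t^2)\le t^{-1}\mathbb EF_p(t)+2t^{-1/2+\kappa}.$$
Iterating, and decreasing $\kappa$, proves (3.1).

Clearly $D(1)\le1$. Suppose equality holds, and discard negligible events. Apply (3.1) with $p=0,1$ to the initial and final portions of an optimal path for $F_1(T)$. Together with the bound on the rightmost path, this shows that it stays within $T^{1/2+\kappa}$ of the line $x=s$ and has weight at least $-T^{1/2+\kappa}$. Concatenate such a path with a reflected one, and correct the endpoint with an extreme path. This gives
$$w(0,0;y,u)\ge-u^{0.51},\qquad|y|\le u/2.\tag{3.2}$$

For an integer $\ell\in[t/4,t]$, let $Y$ be the best weight of a path on $[0,\ell]$ that stays within $t^{0.56}$ of $x=s$. Cut the path above, with $T=\ell\lfloor t^{0.1}\rfloor$, into pieces of duration $\ell$. This gives $\mathbb EY\ge-t^{0.46}$.

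Let $Y'$ be the corresponding variable in a nearby disjoint parallel tube. By (3.2) with $u=t^{0.6}$, either tube can be reached at cost $t^{0.31}$. Since $\mathbb EF_0\le0$, we get $\mathbb E(Y\vee Y')\le2t^{0.31}$. As $Y,Y'$ are i.i.d., it follows that $\mathbb E|Y|\le Ct^{0.46}$.

A tube, a reflected tube and three such connections now give $\mathbb Ew^\flat(0,0;y,t)_-\le Ct^{0.46}$ for $|y|\le t/4$. Also $\mathbb EF_0(t)_+\le\mathbb EF_0(t)_-\le Ct^{0.46}$. By (3.1) and (3.2), the second moments in Proposition 3.1 are at most $Ct^{0.97}$. This is a contradiction for $r=t/4$. ∎

## 4. Box Crossings and Tail Estimates

Let $S(t,r)\ge0$ be the largest weight of a path contained in $[-2r,2r]\times[0,t]$. Let $X(t,r)$ be the largest weight of such a path whose endpoints are at spatial distance $r$. An integer $q$ is *admissible at time $t$* if, for some integer $r\ge1$,
$$\mathbb Ee^{2S(t,r)/q}\le2,\qquad\mathbb Ee^{X(t,r)/q}\le1/100.\tag{4.1}$$

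**Lemma 4.1.** *Assume (4.1). Let $\operatorname{osc}\pi$ be the sum of the spatial ranges of $\pi$ over the intervals $[it,(i+1)t]$. Let $U$ be the maximum of $|\pi|+(q/r)\operatorname{osc}\pi$ over paths in the period $[0,Nt]$ that start in $[-r,r]$. Then*
$$\mathbb Ee^{U/q}\le C^N.\tag{U}$$

*Proof.* Cut the path at multiples of $t$, and whenever it has moved by $r$ since the last cut. Each piece lies in a translate of the box by a multiple of $r$, with three choices given the previous box.

Fix the boxes and integers $a_i$. Consider the event that there are successive pieces of weights at least $a_iq$. Stop at the earliest completion of each piece. By the strong Markov property, the probability is at most the product of the corresponding factors $\mathbb P(X\ge a_iq)$ or $\mathbb P(S\ge a_iq)$.

For any variable $Y$, we have $\sum_ae^{a+1}\mathbb P(Y\ge aq)\le4.4\,\mathbb Ee^{Y/q}$. So each piece of displacement $r$ contributes a factor at most $3\cdot4.4e/100<1/2$. Each of the at most $N$ other pieces contributes a bounded factor. Sum the geometric series. ∎

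The same proof applies to paths that end in, or meet, $[-r,r]$.

Put $t_k=2^k$ and fix an admissible $q_0$ at time $1$. Let $q_k$ be the least integer $q\ge2^{1/8}q_{k-1}$ that is admissible at time $t_k$. Let $r_k$ be the least $r$ satisfying (4.1) for $(t_k,q_k)$. Define
$$\varepsilon_k=q_k/r_k,\qquad\theta_k=r_k/t_k.$$
Call $k$ *free* if $q_k-1\ge2^{1/8}q_{k-1}$.

By (U) at scale $j<k$ and Jensen's inequality, every $q\ge C2^{k-j}q_j$ is admissible at time $t_k$, with $r=\lceil10q/\varepsilon_j\rceil$. So the sequence is well defined, and
$$2^{(k-j)/8}q_j\le q_k\le C2^{k-j}q_j.\tag{4.2}$$
Testing (4.1) with an extreme path gives $r_k\ge cq_k$. Minimality of $r_k$ and Cauchy–Schwarz give
$$\mathbb P\big(X(t_k,r_k-1)\ge-6q_k\big)\ge c.\tag{4.3}$$
Hence $r_k\le2t_k$ for large $k$, and (U) at scale $k-1$ gives $r_k\le Cr_{k-1}$.

The next lemma turns a crossing of positive probability into one of high probability.

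**Lemma 4.2.** *Write $(t,r,q)=(t_k,r_k,q_k)$. Let $\mathcal A,\mathcal B$ be rectangles in $[-Cr,Cr]\times[0,2t]$. Suppose that, with probability at least $p$, they are joined by a path all of whose subpaths have weight at least $-Cq$. Let $\mathcal B^+$ be $\mathcal B$ widened by $q^{2/3}$ sites. For $m\le t$, outside an event of probability $(1-p)^m+C'e^{-t^c}$, there is a path from $\mathcal A$ to $\mathcal B^+$ of weight at least $-C'mq$.*

*Proof.* Let $\mathcal C_a$ be the set of points reached from $\mathcal A$ by paths whose initial portions all have weight at least $-a$. Keep the rings at $(x,s)$ with $(x,s^-)\in\mathcal C_a$, and elsewhere use an independent environment $\omega'$. The hybrid environment is Poisson and has the same set $\mathcal C_a$.

Suppose $\mathcal C_a$ misses $\mathcal B^+$. With conditional probability at least $p$, the environment $\omega'$ contains a path $\pi$ as in the hypothesis. After its last exit from $\mathcal C_a$, this is a path of the hybrid. At the exit it is within one site of $\mathcal C_a$. Chase it from there with an extreme path of the hybrid, and follow it once it is caught.

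Since $q\ge ct^{1/8}$, the following hold throughout the region, outside an event of probability $Ce^{-t^c}$. For every duration $\ell\le C_1q$:

- extreme paths move by $\ell+O(q^{0.6})$;
- by (3.1), weight plus absolute displacement is at most $D(1)\ell+O(q^{0.6})$.

If $\pi$ is uncaught after time $C_1q$, that portion has weight at most $-(1-D(1))C_1q+o(q)$. By Proposition 3.2 this is impossible for large $C_1$. If $\pi$ ends before it is caught, the chaser is then in $\mathcal B^+$.

In either case the hybrid $\mathcal C_{a+C'q}$ meets $\mathcal B^+$. Iterate in $a$. ∎

**Proposition 4.3.** *Let $W_k$ be the maximum of $w^\flat(x,s;y,s')_-$ over $|x|\le r_k$, $0\le s\le t_k$, $|y-x|\le r_k/2$ and $2t_k\le s'-s\le4t_k$. Then*
$$\mathbb P(W_k\ge\lambda q_k)\le Ce^{-\lambda^c}.\tag{L}$$
*The truncation is active with probability at most $Ce^{-ct_k}$.*

*Proof.* The last statement follows from $r_k\le2t_k$.

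Apply (2.2) with $p=0$, duration $2t_k$, cells of length $r_k$ and $\lambda=1/(2q_k)$. By (U), $\mathbb Ee^{Y_i/q_k}\le Ce^{-|i|}$. So with probability at least $c$, some path of duration $2t_k$ from cell $0$ has weight at least $-Cq_k$. By (U) again, we may require all its subpaths to have weight at least $-Cq_k$. The same is true of the path in (4.3). Taking subpaths, we get moves of any prescribed duration at most $2t_k$, and moves of any prescribed displacement at most $r_k/2$.

Let $j=k-J$, and use cells of size $r_j/10\times t_j/10$. Each move joins some fixed pair of cells with probability at least $c(J)$. For large $k$, Lemma 4.2 gives its cost a stretched exponential tail at scale $C(J)q_k$.

To join $(x,s)$ to $(y,s')$, use a move of displacement $y-x$, then a move of suitable duration, then the reflection of the latter. Link these to each other and to the endpoints by four passages of scale $j$. There are $C(J)$ choices of cells in all. Hence, for $p\ge p_0(J)$,
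$$\|W_k\|_p\le C(J)p^Cq_k+8\|W_{k-J}\|_p .$$
Take $J=32$ and use (4.2). Induction gives $\|W_k\|_p\le Cp^Cq_k$. ∎

We call the passages supplied by (L) *connectors*. Comparing (U) at one scale with connectors at another gives, for large $j$ and $j\le k\le2j$,
$$\varepsilon_k\le C\varepsilon_j,\qquad\theta_k\le C\theta_j,\qquad D(\varepsilon_k)\le Cq_k/t_k,\qquad D(C\varepsilon_k)\ge q_k/t_k.\tag{4.4}$$

**Lemma 4.4.** *For each large free $k$ there is $\tau\in[2t_k,4t_k]$ with the following two properties. With probability at least $c$, some path from $(0,0)$ to $(0,\tau)$ inside $[-Cr_k,Cr_k]$ has weight at least $cq_k$. Also, $\mathbb Ew^\flat(0,0;0,\tau)\le-cq_k$.*

*Proof.* By (U), choose an absolute $M$ such that $\mathbb P(X(t_k,Mr_k)\ge-10q_k)\le10^{-5}$. For the pair $(Mr_k,q_k-1)$, the first condition in (4.1) would imply the second. Since $k$ is free, the first must fail.

A stopping argument gives $\mathbb P(S\ge a+b+1)\le\mathbb P(S\ge a)\mathbb P(S\ge b)$. Therefore $\mathbb P(S(t_k,Mr_k)\ge cq_k)\ge1/2$.

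Locating the endpoints of such a path in cells of scale $k-J$ costs a factor $2^{-CJ}$. Follow the path by a reflected copy, using three connectors of that scale. They cost more than $cq_k/10$ with probability at most $C\exp(-2^{cJ})$. Fix a large $J$ and repeat the construction until the duration lies in $[2t_k,4t_k]$. This proves the first property.

The variable $w^\flat(0,0;0,\tau)$ has mean $-m\le0$, so its variance is at least $cq_k^2$. Sum $M$ successive copies along each of two vertical lines at distance $M^{1/4}r_k$. By (U) and (L), the two sums are independent up to an error negligible in $M$. Connect to the better line. This gives
$$0\ge-Mm+cM^{1/2}q_k-CM^{1/4}q_k.$$
Take $M$ large. ∎

Proposition 3.1, (U) and (L) give $q_k^2\ge r_k/k^C$. Next, adding a ring on a geodesic raises its weight by one. So the covariance of $F_0(2t_k)$ with the number of rings in $[-Cr_k,Cr_k]\times[0,2t_k]$ is at least $ct_k$. Cauchy–Schwarz gives $q_k^2\ge ct_k/r_k$. Thus $q_k\ge2^{k/5}$ for large $k$.

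Call $K$ a *record* if $q_j\le2^{-(K-j)/6}q_K$ for all $j\le K$. We have shown that there are infinitely many records.

## 5. Regular Scales

Fix records $K_n\to\infty$, and reindex so that $K_n$ becomes scale $0$. In Sections 5–7 we let $n\to\infty$ before every other limit, passing to subsequences as needed. In particular, the set $\mathsf F_0$ of free scales $k\le0$ does not depend on $n$. The distinction between $w$ and $w^\flat$ disappears in this limit. Working *in $k$-units* means dividing time, space and weight by $t_k$, $r_k$ and $q_k$.

By (4.2) and the record property, $|\mathsf F_0\cap[-d,0]|\ge cd$.

Suppose a set $E$ satisfies $|E\cap[-d,0]|\ge\rho d$ for large $d$. Let $E^*$ consist of those $k\in E$ such that $E$ has density at least $\rho^2/16$ in every interval of $(-\infty,0]$ containing $k$. A violating interval that meets $[-d,0]$ lies in $[-2d/\rho,0]$. Taking a cover by such intervals with overlap at most two shows that $E^*$ has lower density at least $\rho/2$.

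Define $\mathsf F_{i+1}=\mathsf F_i^*$ for $0\le i\le4$. Thus $\mathsf F_i$ has density at least $c$ in every interval that meets $\mathsf F_{i+1}$.

**Lemma 5.1.** *For $i\le j\le0$, we have $\varepsilon_j\le C2^{-c|\mathsf F_0\cap[i,j]|}\varepsilon_i$.*

*Proof.* By (4.4), it suffices to bound, for each $M$, the number of free scales with $\varepsilon_k\in[\varepsilon/M,\varepsilon]$.

Define the *price* of a route $(y,t)$ as $-\mathbb Ew(0,0;y,t)/y\ge0$. At the first such scale, (L) gives a route of price at most $C\varepsilon$, with $\|w\|_2\le C_1\varepsilon y$.

Given such a route, take a later one of these scales $k$, with $r_k/y$ large. Concatenate $m=L\lceil3Cr_k/y\rceil$ copies of the route. Test the event of Lemma 4.4 at $L$ equally spaced junctions. The tests are independent. At the first success, take that vertical path and continue along the chain delayed by $\tau$. If there is no success, add a vertical connector at the end.

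Apply Kolmogorov's inequality to the two chains. The mean weight of the new route exceeds $m$ times the old mean by at least
$$cq_k-C(1-c)^{L/2}q_k-CC_1\varepsilon y\sqrt m .$$
Fix $L$ large, then take $r_k/y$ large. The price drops by $c(M)\varepsilon$. By (4.2), this uses a number of scales bounded in terms of $M$ and $C_1$. The new route satisfies a second-moment bound of the same form. Prices are nonnegative, so the step can be repeated only boundedly often. ∎

**Lemma 5.2.** *Let $\ell\in\mathsf F_1$ and $|p|\le1/2$ in $\ell$-units. With probability at least $1-Ce^{-N^c}$, the following holds for all $|x|,|s|\le N^{10}$ and $0\le t\le N$:*
$$\Big|\max_y\{w(x,s;y,s+t)+p(y-x)\}-D(p)t\Big|\le N^{1-c}.$$
*The same holds when the endpoint is fixed and the starting point is free.*

*Proof.* For $t\le N^{1/2}$, use (U) and (L). Otherwise, split time into slabs of equal duration in $[2,4]$. By (U) we may restrict space to a window of length $N^2$.

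Lemma 5.1 gives $\varepsilon_{\ell-i}\ge c2^{\gamma i}$ for some small $\gamma>0$. Put $\Lambda=N^{\gamma/100}$. With the required probability, every tilted slab is at most $\Lambda$, and is at least $-\Lambda$ for displacements at most $1/2$. By (U) at scale $\ell-\frac12\log_2N$, it is less than $-2N\Lambda$ for displacements greater than $N^{1-\gamma/4}$. Such steps are never used. Conditioning each slab on these bounds, Lemma 2.1 gives concentration at scale $N^{1-c}$ around a constant $m$.

In the forward case, superadditivity gives $m\le D(p)t+CN^{1-c}$. Connectors and a union bound make the concentration uniform in $x,s,t$. The resulting upper bound applies to all paths, so it also covers the backward case.

Finally, apply (2.2) with $\lambda=N^{c'-1}$, where $c'$ is much smaller than $c$. By (U), the exceptional events and the distant cells contribute negligibly. In both cases we obtain $D(p)t\le m+CN^{1-c'}\log N$. ∎

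**Lemma 5.3.** *For $i\le j\le0$, we have $\theta_j\le C2^{-c|\mathsf F_2\cap[i,j]|}\theta_i$.*

*Proof.* Suppose that very many scales in $\mathsf F_2$ have $\theta_k$ within a fixed factor of each other. Fix a large $d$. The function $D(p)/p$ is nondecreasing, and (4.4) bounds it on the relevant range. By Lemma 5.1 and pigeonholing, one of these scales $k$ has the following properties in $k$-units:

- $D(p)/p$ varies by at most $2^{-Cd}$ on $[1/2,2^{Cd}]$;
- $\theta_\ell\le C$ for $k-Cd\le\ell\le k$.

Put $\theta=2D(1/2)$. Choose $\ell\in\mathsf F_1$ with $k-\ell$ comparable to $d$, and put $P=\varepsilon_\ell/2$.

We first show that straight passages lose weight. Let $Y$ be the best weight from $[-\eta,\eta]$ at time $0$ to $\theta s_0+[-\eta,\eta]$ at time $s_0$. Choose $\eta$ small and $2s_0$ slightly below the time $\tau$ of Lemma 4.4. Two reflected copies of $Y$ and three small connectors give a vertical passage of duration $\tau$. Lemma 4.4 then implies that
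$$\mathbb E[Y\vee(-A)]\le-c\tag{5.1}$$
for a large constant $A$. Indeed, (5.1) follows from (U) if $\mathbb P(Y<-A)\ge C/A$. Otherwise, (U) and (L) bound the error from this event by $CA^{-1/2}$.

Split an optimal path for $F_{1/2}(s_0\lfloor P\rfloor)$ into pieces of duration $s_0$. Let their weights be $a_i$ and their displacements $\theta s_0+e_i$. Apply Lemma 5.2 at scales $\ell$ and $k$, and (U). With probability tending to one as $d\to\infty$,
$$a_i+Pe_i\le P^{1-c},\qquad a_i\le P^{c/10},\qquad\sum a_i\le P^{1-c},\qquad\sum(a_i+e_i/2)\ge-P^{1-c}.$$
The first, third and fourth bounds give $|\sum e_i|+|\sum a_i|\le CP^{1-c}$. The second then gives $\sum|a_i|\le CP^{1+c/10}$. Using the first again, $\sum|e_i|\le CP^{1-c}$.

Group the pieces into runs of length $P^{c/2}$. All but $CP^{1-c}$ runs have $\sum|e_i|\le\eta/2$. By (5.1), independence and a union bound over starting cells, each such run has weight at most $-cP^{c/2}$. The other runs contribute at most $o(P)$. So $\sum a_i\le-cP$, a contradiction. ∎

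**Lemma 5.4.** *There is $n_0$ with the following property. Let $\ell'<\ell$ lie in $\mathsf F_2$, with at least $n_0$ elements of $\mathsf F_2$ between them. Let $N\ge C2^{C(\ell-\ell')}$ and $T=Nt_\ell$. The following holds with probability at least $1-Ce^{-N^c}$ throughout a given box of side $N^5$ in $\ell$-units.*

*Every geodesic with duration in $[N^{-c}T,T]$ and net speed at most $\theta_\ell$ has net speed at most $\theta_{\ell'}$ on each initial or final portion of duration at least $N^{-c}T$.*

*Proof.* By Lemmas 5.1 and 5.3 and (4.4), there is an intermediate $j\in\mathsf F_2$ such that $p=\varepsilon_j/4$ satisfies
$$D(p)/p\ge2\theta_\ell,\qquad D(2p)/p\le\theta_{\ell'}/2.$$
Apply Lemma 5.2 at scale $j$ with tilts $0,p,2p$. After decreasing $c$, its error is at most $p\theta_\ell N^{-c}T/10$.

Consider an optimal path with tilt $p$ that has the same start and duration as our geodesic. Comparing tilts $0$ and $p$ shows that it ends to the right of our geodesic. By switching, the pointwise maximum of the two paths is also optimal for tilt $p$. Comparing tilts $p$ and $2p$ bounds the speed of its initial portions by $\theta_{\ell'}$. The other three bounds are symmetric. ∎

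**Lemma 5.5 (Continuity).** *Work in $k$-units, where $k\in\mathsf F_3$ or $k$ is any fixed integer. Outside an event of probability $C\exp(-\delta^{-c})$, the following holds for all passages in $[-\delta^{-c},\delta^{-c}]^2$ of duration at least $\delta^c$. Moving the endpoints by at most $\delta$ changes $w$ by at most $\delta^c$. The constants are uniform over $\mathsf F_3$.*

*Proof.* By density, we can find any prescribed number of elements of $\mathsf F_2$ in an interval of bounded length. We can place this interval near a scale $\ell$ for which $k-\ell$ is a small multiple of $\log(1/\delta)$. By Lemma 5.3, the passages in question have net speed much smaller than $\theta_\ell$.

A bounded number of applications of Lemma 5.4 bounds the speed by $\theta_\ell/100$ on end portions of duration $2^{(k-\ell)/16}t_\ell$. Replace these portions by connectors to the new endpoints. By (U), (L) and (4.2), the loss is at most $C2^{(k-\ell)/16}q_\ell\le C2^{-(k-\ell)/16}$. ∎

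A *base scale* is either an element of $\mathsf F_4$, in which case constants are uniform, or a fixed integer, on which constants may depend. In statements about one base scale we call it $0$.

*Point data* take bounded values on a bounded finite set, or on an i.i.d. random set of fixed density in base units. Elsewhere they equal $-\infty$. For terminal data we replace $-\infty$ by $-4^{K_n}$ in microscopic units, so that all pairings are finite. *Flat data* are identically zero.

**Lemma 5.6 (Local regularity).** *Let $k\in\mathsf F_3$ lie below the base, and use $k$-units. Put $\tau_m=\tau_0^{(1+c)^m}$ for a large constant $\tau_0$. For each unit space-time cell there are events $\mathcal K_m$, determined by the rings within time $3\tau_{m+1}$ of the cell, with $\mathbb P(\mathcal K_m^c)\le Ce^{-\tau_m^c}$. Outside an event negligible in $2^{|k|}$, they have the following property.*

*Let $A$ be the evolution, in either direction, of flat or point data. Let $z=(x_0,s_0)$ lie in the cell. Assume that, in base units, $|x_0|\le2^{c|k|}$ and the age $s_0$ is bounded. For point data, assume also that $s_0\ge2^{-c|k|}$ in base units. If $\mathcal K_{m'}$ holds for all $m'\ge m$, then*
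$$|A(x,s)-A(z)|\le C(\tau_m+|x-x_0|),\qquad|s-s_0|\le2\tau_m,\tag{5.2}$$
*for $x$ within one base unit of $x_0$. The upper bound on $A(x,s)$ holds for all $x$. During this period, optimal paths ending in the cell stay within $C\tau_m$ of $x_0$.*

*Proof.* Choose $\ell_0<\ell_1<\cdots$ in $\mathsf F_2$, separated as in Lemma 5.4, with $0\le\ell_m-k\le C(m+1)$ and $\theta_{\ell_0}\le1/100$. Only $m\le C\log|k|$ is needed.

Let $\mathcal K_m$ require the following near the cell:

- the conclusion of Lemma 5.4 for $(\ell_m,\ell_{m+1})$ and durations $\tau\in[\tau_m,\tau_{m+1}]$;
- for these durations, weight plus range is at most $C\tau$, and passages of speed at most $1/10$ cost at most $C\tau$;
- optimal paths for flat data, with these durations, have net speed at most $\theta_{\ell_{m+1}}$.

The last requirement has the stated probability by (U) and (L) at scale $\ell_{m+2}$. For point data, the corresponding speed bound on the whole optimal path follows from Lemma 5.3. Descending in $m$, we get speed at most $1/100$ on all end portions of duration at least $\tau_m$.

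To compare two points at distance at most $\tau$, where $\tau\ge\tau_m$, follow the optimal path of one for time $100\tau$ and connect to the other. If flat data are reached first, both values are $O(\tau)$. This proves (5.2). The range bound follows from the second requirement. Beyond one base unit, the upper bound follows from (U), (L) and $\varepsilon_k\ge c2^{c|k|}\varepsilon_0$. ∎

## 6. Spikes and Coalescence

**Lemma 6.1 (Spikes).** *Let $k\in\mathsf F_3$ and use $k$-units. Given $a\ge1$ and small $\eta,\delta>0$, put $P=10a/\eta$. There is a slab of duration at most $\eta$, and an event determined by its rings in $[-\eta,\eta]$, with the following properties. The event has probability at least $c(a,\eta,\delta)$, uniformly for $a$ in bounded sets. Conditionally on it, with probability at least $1-\delta$:*

*(a) Some path crosses the slab inside $[-\eta,\eta]$ with weight at least $a-2\eta$.*

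*(b) A path that meets $[-1/\eta,1/\eta]$ and avoids $[-\eta/2,\eta/2]$ has weight at most $\eta-P\cdot\text{range}$.*

*(c) A path from $x$ to $y$ that meets $[-\eta/2,\eta/2]$ has weight at most $a+2\eta-P(|x|-\eta)_+-P(|y|-\eta)_+$.*

*Proof.* By (U) and Lemma 5.1, property (b) has probability tending to one as the duration tends to zero. Fix a duration so short that, with probability at least $1/2$, the conditional probability of (b) given the rings in $[-\eta,\eta]$ is at least $1-\delta$.

This requirement is independent of the rings in $[-\eta/2,\eta/2]$. In that strip, concatenate the paths of Lemma 4.4 at a small free scale $j$. Since $q_j/t_j\to\infty$ as $j\to-\infty$, this produces weight at least $a$ with probability bounded below.

Choose a time mesh so fine that, keeping half of this probability, no path in $[-\eta,\eta]$ gains more than $\eta$ within a mesh interval. Take a minimal union of consecutive mesh intervals that contains a path in $[-\eta,\eta]$ of weight at least $a$. Remove its first and last intervals. The remaining slab satisfies (a), and all its paths in $[-\eta,\eta]$ have weight less than $a$. By pigeonholing, a deterministic slab has these properties, together with the conditional bound for (b), with probability bounded below.

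For (c), cut the path at its first and last visits to $[-\eta/2,\eta/2]$. Between those visits, each excursion that leaves $[-\eta,\eta]$ costs at least $4a$ by (b). Each intervening piece gains less than $a$. ∎

We call this conditioned slab a *spike of height $a$*. We say that a slab has *rank one* on $I\times I'$ if its entries there have the form $\alpha(x)+\beta(y)$.

**Lemma 6.2 (Coalescence).** *At a base scale, fix $R$, $\delta>0$ and a compact range of positive durations. For small $\eta$, a slab has rank one on $[-R,R]\times[-\eta,\eta]$ with probability at least $1-\delta$. The same holds with the two intervals exchanged.*

*Proof.* First take $j\in\mathsf F_3$, use $j$-units, and consider the duration $\tau$ of Lemma 4.4. For some $c_1>0$, the vertical passage exceeds $c_1$ with probability at least $c$, and is below $c_1/4$ with probability at least $c$. By Lemma 5.5, all passages between two copies of a sufficiently small interval $I$ are close to it with high probability. So the increasing event that one of them exceeds $c_1/2$ has probability at most $1-c$. By the BK inequality [7], it has $m$ disjoint occurrences with probability at most $(1-c)^m$.

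Divide $I$ into $M$ equal subintervals. Consider the rightmost vertical geodesics at their endpoints, which are ordered. If two consecutive ones meet, (2.1) gives rank one on the square of that subinterval. If $m$ consecutive pairs fail to meet, there are $m$ disjoint geodesics. Take $m$ large and $M=2m$. Translation invariance gives a fixed small interval $I'$ such that rank one holds on $I'\times I'$ with probability at least $c$.

Place such a slab between two spikes of height $a$ that are much narrower than $I'$. Put this structure at time distance $t_j$ before the target point, and call the resulting event $E_j$. By Lemma 5.6, the profiles from $-R$ and $R$ satisfy (5.2) on arrival, with a tight constant. They are independent of $E_j$.

For large $a$, conditionally on $E_j$, optimal paths from $\pm R$ to all targets within $r_j$ therefore use both spikes, with probability at least $1-\delta/4$. In that case the two final profiles differ by a constant there, and (2.1) gives rank one.

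For well separated $j$, the events $E_j$ are independent and have probabilities bounded below. With enough scales, the number that occur is at least half its mean with probability $1-\delta/2$. The expected number that occur and fail is at most $\delta/4$ times that mean. Markov's inequality finishes the proof. ∎

## 7. Columns and Steps

### 7.1. The measures

An *experiment* at a base scale consists of ordered finite point data $A_1,A_2$, and flat or point terminal data $b_0$. The positions and values defining $A_1,A_2$ may be random in a compact set, with the two supports a positive distance apart.

A *state* consists of two ages $s,u$, an offset $\xi$, and two independent histories. They produce a labelled profile $A=A_s$ and a profile $b=b_u$. With a further independent slab $L$ of duration $t_k$, define
$$G^{\rm col}=\langle(I_{r_k}A)\hat L,b\rangle-\langle I_{r_k}(AL),b\rangle,$$
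$$G^{\rm step}=\tfrac12\sum_{e=\pm q_k}\big(\langle(J_eA)L,b\rangle-\langle J_e(AL),b\rangle\big).$$
Both are nonnegative by Lemma 2.2. Call the state *$k$-pivotal* if
$$\min\{A(\zeta-1),A(\zeta)\}+b(\zeta)\ge\langle A,b\rangle-q_k.$$
For a function $g$ of the state, set, in base units,
$$\mathbb C_k(g)=\int\frac{\mathbb E[gG^{\rm col}]}{t_kq_k^2},\qquad\mathbb S_k(g)=\int\frac{\mathbb E[gG^{\rm step}]}{t_kq_k^2},\qquad\nu_k(g)=\int\frac{\mathbb E[g;\ k\text{-pivotal}]}{t_kq_k},$$
and put $\mu_k=\mathbb C_k+\mathbb S_k+\nu_k$.

The integrals are with respect to $ds\,du\,d\xi$ over bounded ranges. The range of $u$ starts at $u_0-t_k$, where $u_0>0$ for point data and $u_0=0$ for flat data. For $u<0$ we put $b_u=0$ and shorten $L$ to duration $t_k+u$. Events negligible in $2^{|k|}$ contribute $o(1)$ to $\mu_k$, by (U) and (L).

Both gains telescope. Glue the two histories and the slab into one environment of duration $T$. Then $\mathbb EG^{\rm col}$ is the decrease of $\mathbb E\langle I_{r_k}A_s,b_{T-s}\rangle$ over $[s,s+t_k]$. Pathwise, $G^{\rm step}$ is the decrease of
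$$Z(s)=\tfrac12\big(q_k-|M_{\rm left}(s)-M_{\rm right}(s)|\big)_+.$$
Here $M_{\rm left}$ and $M_{\rm right}$ are the maxima of $A_s+b_{T-s}$ over the two labels.

Put $\Xi=\langle A_2,b\rangle-\langle A_1,b\rangle$, computed in the glued environment. Then $Z(0)=\frac12(q_k-|\xi-\Xi|)_+$. Consequently, for events $E_T$ of the glued environment,
$$\mathbb S_k(E_T)\le\tfrac12\int\mathbb P(E_T)\,dT,\qquad\mathbb S_k(|\xi-\Xi|\le\eta q_k)\le C\eta.\tag{7.1}$$

A function $g\in[0,1]$ of the state is *stable* if the following holds for every fixed $M$. Suppose we resample, shorten or lengthen the last $Mt_k$ of the histories, and move $\xi$ by at most $Mq_k$. Then $g$ changes by $o(1)$ as $k\to-\infty$, provided that both versions of the histories avoid a negligible event. We take test functions to be supported strictly inside the ranges of integration, except at $s=0$ and, for flat data, at $u=0$.

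By Lemma 5.5, a Lipschitz function of $(s,u,\xi)$ and of pairings of profiles with ages bounded below is stable. For the functions we use, the exceptional event can be taken to be a failure of Lemma 5.5, (U) or (L) in the glued environment. So (7.1) also applies to it.

### 7.2. Attaching spikes

Use $k$-units, with $k\in\mathsf F_4$. Put $\mathsf m=A(\zeta)+b(\zeta)$. Call $(A,b)$ *good*, with parameters $\lambda,\delta,\varpi$, if:

- **(G1)** Both profiles differ from their values at $\zeta$ by at most $\lambda(1+|x-\zeta|)$ within one base unit of $\zeta$. The upper bounds hold everywhere.
- **(G2)** On $[\zeta-10,\zeta+10]$, the profile $A$ has modulus of continuity $\varpi$, down to a resolution that vanishes as $n\to\infty$.
- **(G3)** For a fresh slab $L$ of any fixed duration at most $10$, and any fixed $|d|\le1$,
$$\mathbb P\Big(\max_y\{AL(y)+b(y+d)\}>\mathsf m+\lambda\Big)\le\delta.$$

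Translate space so that the integer nearest to $\zeta$ is $0$, and let $d=3$ or $5$. Extend the history of $A$ by spikes at $-d$ and $d$, of heights $a+O(\lambda)$. Extend the history of $b$ by a spike of height $a$ at $0$. Then continue both with fresh clocks for time at most $3$.

Let $w_1,w_2,w_3$ be the evolutions of point masses at these three sites, started after the spikes. They define the *canonical experiment* at base $k$, whose law does not depend on $(A,b)$.

Fix small $\tau,\eta'>0$, a large $R$, and a bounded target $\xi_*$. Let $\mathcal E$ be the event that, at age $\tau$ after the spikes and on $[-R,R]$,
$$A=(\alpha_1+w_1)\vee(\alpha_2+w_2),\qquad b=\alpha_3+w_3,\tag{7.2}$$
with the corresponding labels, and that $\xi':=\alpha_1-\alpha_2$ is within $\eta'$ of $\xi_*$. We include the conclusions of Lemma 6.1 in $\mathcal E$.

For tall and narrow spikes, $\mathcal E$ has conditional probability as close to one as we wish. Indeed, (G1), (U) and Lemma 6.1 force optimal paths to $[-R,R]$ to leave the spike slabs through three tiny intervals. Lemma 6.2 then gives (7.2) exactly. By (G2) and Lemma 5.5, $\alpha_1$ and $\alpha_2$ are arbitrarily close to $A(\mp d)$ plus the respective spike heights. We choose those heights as functions of $A$ to hit the target.

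On $\mathcal E$, consider the best total value of a pair of paths that are in $[-R,R]$ at age $\tau$ on both sides. It is the same for the actual profiles and for the canonical profiles on the right of (7.2). Define the *margin* $\mathcal M$ as this value minus the best value of all other pairs, actual or canonical.

If $\mathcal M\ge5$, then the conditional means of $G^{\rm col}$ and $G^{\rm step}$ at a scale $\ell\to-\infty$ agree with those of the canonical experiment at offset $\xi'$, up to negligible errors. This is because, by Lemma 5.5, each maximum defining a gain uses only sites within $1$ of optimality. At those sites the values and labels agree.

To bound the margin, take $R_0$ large and define two events.

- $\mathcal H$: after the spikes, every path meeting $[-R_0,R_0]$ has $|\pi|+2\lambda\cdot\text{range}\le R_0^{1/2}$. Also, $w_i(0)\ge-R_0^{1/2}$ at all ages at least $\tau$.
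- $\mathcal F$: every path through the whole extension that avoids $[-R_0,R_0]$ has total value at most $\mathsf m+\lambda$.

By (U), (L) and Lemma 5.1, $\mathbb P(\mathcal H)\to1$ as $R_0\to\infty$. By (G3), $\mathbb P(\mathcal F)\ge1-\delta$. The event $\mathcal F$ depends only on rings outside the strip.

Choose $R_0$, then $R$, then $a$ sufficiently large. A path that leaves the window at age $\tau$ and visits the strip pays a large lateral cost or misses a spike. Hence
$$\mathcal M\ge10\quad\text{on }\mathcal E\cap\mathcal H\cap\mathcal F.\tag{7.3}$$

Finally, we fix $\tau$ once and for all. In the canonical experiment with $T\in[1,2]$, and for all step sizes at most $1$, the event
$$|\Xi|\le C,\qquad Z(3\tau)=Z(0),\qquad Z(T-3\tau)=0\quad\text{for all offsets}\tag{7.4}$$
has probability at least $1/2$ when $\tau$ is small. At age $3\tau$, each optimal path is still near its own source, where the other source is very costly. At age $T-3\tau$, all nearly optimal sites are close to $0$, and Lemma 6.2 gives them the same label.

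### 7.3. Comparison up to constants

Let $\pi_k(g)$ be defined like $\nu_k(g)$, with "$k$-pivotal" replaced by "good". Let $\pi_k^\eta$ also require $\Delta(4)-\Delta(-4)\ge\eta$, in the coordinates of Section 7.2.

**Lemma 7.1.** *Fix goodness parameters, with $\delta$ below an absolute constant. For $k\in\mathsf F_4$ far below the base and stable $g$,*
$$\pi_k(1)\le C,\qquad\pi_k(g)\le C\min\{\mathbb C_k(g),\mathbb S_k(g)\}+o(1),\qquad\pi_k(1)-\pi_k^\eta(1)\le C\eta.$$

*Proof.* If the age of $b$ is negative, first replace it by a flat evolution with age uniform in $[0,t_k]$. By Markov's inequality this preserves goodness with probability bounded below, after changing the parameters. We use the same replacement later.

Attach spikes with $d=3$. By (7.4), choose $\xi_*$ so that (7.4) and $|\Xi-\xi_*|\le1/4$ hold with probability at least an absolute constant. By (7.3), the extension then makes $Z$ drop by at least $cq_k$, with probability bounded below in terms of the parameters. A given time can lie in such an extension only for starting ages in an interval of length $Ct_k$. Integrating over ages gives the bound by $\mathbb S_k(g)$. By (7.1), it also gives $\pi_k(1)\le C$.

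On this event, optimal paths for both $A_1$ and $A_2$ use a spike, so they enter the extension in $[-4,4]$. Hence $\xi$ and $\Xi$ both lie in $[\Delta(-4),\Delta(4)]$. The second bound in (7.1) gives the last assertion.

For $\mathbb C_k$, extend only $b$, by one tall narrow spike. By (G1), after the slab $L$ the cut lies in a bounded interval with high probability. So some point of a fixed finite mesh lies in the middle half of the empty interval of $I_{r_k}(AL)$. If the spike is there, $(I_{r_k}A)\hat L$ reaches it at bounded cost. On the other hand, (G1), (G3) and Lemma 6.1 bound $\langle I_{r_k}(AL),b\rangle-\mathsf m$ independently of the spike height. Thus $G^{\rm col}\ge q_k$ with probability bounded below. ∎

**Proposition 7.2.** *For $k\in\mathsf F_5$ far below the base, $\mu_k(1)\le C$. For every $\delta>0$ there are goodness parameters, with failure probability at most $\delta$ in (G3), and constants $\eta>0$ and $C_\delta$, such that*
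$$\mu_k(g)\le\delta+C_\delta\pi_k^\eta(g)+o(1)\qquad(k\to-\infty,\ k\in\mathsf F_5)\tag{7.5}$$
*for all stable $g$. The constants are uniform over canonical experiments.*

*Proof.* Take $k\in\mathsf F_4$ and use $k$-units. We may discard states with $s\le2^{-c|k|}$ in base units. Indeed, pivotality or a positive gain requires a point, or two adjacent points, to be reached cheaply from both sources. At such ages this has negligible probability by (U) and Lemma 5.1. Similarly, we may assume that the cut is within $2^{c|k|}$ base units of the origin.

*Step 1: local failures.* The *outer pair at depth $\tau$* is $(A_{s-\tau},b_{u-\tau})$. Say that index $m$ succeeds if the following hold.

- The events $\mathcal K_m$ hold at the cut, for the history of $AL$ and for that of $b$.
- In $L$ and $\hat L$, paths meeting the $\tau_{m+1}$-neighborhood of the cut have weight plus $C$ times range at most $\tau_m$. Here $C$ exceeds twice the constant in (5.2).
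- Let $y$ be the first maximizer of the outer pair at depth $\tau_{m+1}$. The passages through the removed histories from $y$ to $y$ and to $y-1$, with or without $L$, cost at most $C\tau_{m+1}$.

Suppose all indices from $m$ onward succeed. The cut lies between the optimal paths to its two neighboring sites. So during the last $\tau_{m+1}$ it moves by at most $C\tau_{m+1}$.

If a gain is positive, its optimal path meets the cut, by Lemma 2.2. By (5.2), its value is at most $A(\zeta)+b(\zeta)+C\tau_m$. Therefore both gains are at most $C\tau_m$.

The third requirement carries the outer maximum into each of the pairings that define the gains, at cost $C\tau_{m+1}$. The only exception is when $y$ falls in the inserted empty interval. Then $y$ is near the cut, and (5.2) bounds the outer maximum directly. Thus, on the support of $\mu_k$, the outer pair at depth $\tau_{m+1}$ is pivotal with tolerance $C\tau_{m+1}$.

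Let $k_m$ be the first element of $\mathsf F_4$ above $k+C\log\tau_m$. We cap $k_m$ at a fixed scale below the base, where $\nu$ is trivially bounded. By (4.2), pivotality with tolerance $C\tau_{m+2}$ implies $k_m$-pivotality.

If $m$ is the largest failing index, the outer pair at depth $\tau_{m+2}$ is therefore $k_m$-pivotal. Given the histories up to that depth, failure at index $m$ has probability at most $Ce^{-\tau_m^c}$. Here we take a union bound over the $O(\tau_{m+2})$ possible cells of the cut. Accounting for the normalizations, these states have $\mu_k$-mass at most
$$Ce^{-\tau_m^c}\,2^{C(k_m-k)}\nu_{k_m}(1).\tag{7.6}$$
Failures with $\tau_m\ge2^{c|k|}$ are negligible.

*Step 2: goodness.* Suppose all indices from $J$ onward succeed. Consider the outer pair at depth $\tau=\tau_{J+1}$. It satisfies (G1) with $\lambda=C\tau$.

Fix any $C_2$. By Lemma 5.5, we can choose $\varpi$ so that (G2) fails with conditional probability at most $\tau^{-C_2-C}$, given the histories up to depth $\tau_{J+2}$.

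Suppose (G3) fails with $\lambda=C'\tau$ and $\delta=\tau^{-1/2}$. The removed history contains $c\tau$ disjoint slabs of the offending duration. Given the outer pair, each independently contains a path violating the bound in (G3) with probability at least $\tau^{-1/2}$. Extend the first such path by connectors through the rest of the removed histories, adjusting its endpoint as in Step 1. Outside conditional probability $Ce^{-\tau^c}$, this succeeds at cost at most $C\tau$. For large $C'$ it rules out both pivotality and a positive gain.

So for $J\ge J(C_2)$, the states whose outer pair is not good, together with those in (7.6), have mass at most
$$\sum_{m\ge J}\tau_m^{-C_2}2^{C(k_m-k)}\nu_{k_m}(1)+o(1).\tag{7.7}$$
The remaining states contribute at most $C(J)\pi_k(g)+o(1)$ to $\mu_k(g)$. Their total mass is at most $C(J)$ by Lemma 7.1.

*Step 3: induction.* Define
$$V(k)=\max_{k\le j\le0}\big\{C(j-k)-C_1|\mathsf F_4\cap[k,j)|\big\}\ge0.$$
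For large $C_1$, we have $V=0$ on $\mathsf F_5$. Since $|\mathsf F_4\cap[k,k_m)|\le C\log\tau_m$,
$$2^{C(k_m-k)+V(k_m)}\le\tau_m^{C_3}2^{V(k)}.$$
Take $C_2=C_3+1$ and $J$ large. Induction downward in $k$, using (7.7), gives $\mu_k(1)\le C2^{V(k)}$.

For $k\in\mathsf F_5$, the sum in (7.7) is now at most $C\sum_{m\ge J}\tau_m^{-1}$. Increase $J$ to make it less than $\delta/2$. Then choose $\eta$ by the last assertion of Lemma 7.1. ∎

We will use the following consequence of (7.5) and Lemma 7.1.

> **(AC)** If a stable function has small integral under $\mathbb S_k$ or under $\mathbb C_k$, then it has small integral under $\mu_k$. This holds as $k\to-\infty$ in $\mathsf F_5$, with a modulus independent of the function.

### 7.4. The ratio limit

**Proposition 7.3.** *Fix countably many experiments and stable functions. There are $\sigma\in(0,\infty)$ and a sequence $\ell\to-\infty$ in $\mathsf F_5$ such that, for each of them,*
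$$\frac{q_\ell^2}{r_\ell}\,\mathbb C_\ell(g)-\sigma^2\,\mathbb S_\ell(g)\longrightarrow0.\tag{7.8}$$
*Here all experiments are expressed in the units of the record scale $0$.*

*Proof.* We first add a reference experiment. It has point masses at $0$ and $x$, flat terminal data, $T$ near $2$, and $x$ uniform on $[x_0,x_1]$. Take $x_0$ small, $x_1$ large, and a wide cutoff $g$ in $\xi$.

Lemma 6.2 gives $\mathbb S_\ell(g)\ge c$. So $\mathbb C_\ell(g)\asymp1$, by (AC) and Proposition 7.2. Telescoping in time and then in $x$ expresses $(q_\ell^2/r_\ell)\mathbb C_\ell(g)$ through the difference between $x=x_1$ and $x=x_0$ of $\mathbb E\max\{b_T(0),b_T(x)-\xi\}$. The integrated difference is bounded. It is also bounded below: $b_T$ is continuous, its distant values are almost independent, and spikes give it positive variance. Hence
$$q_\ell^2/r_\ell\asymp1\qquad(\ell\in\mathsf F_5).\tag{7.9}$$
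By diagonalization, it is enough to treat finitely many experiments and to find a common bounded $\Lambda$ with $\mathbb C_\ell(g)\approx\Lambda\mathbb S_\ell(g)$ to any prescribed accuracy.

*Step 1: weights that select the canonical experiment.* Fix $\delta$, and take the parameters and $\eta$ from Proposition 7.2. Let $k\in\mathsf F_5$ and $d=5$.

Choose a Lipschitz cutoff $\varphi$ on states of the canonical experiment. It is supported where both ages lie in $[2\tau,3]$ and $|\xi'-\xi_*|\le\eta/8$. It equals one where both ages lie in $[5\tau/2,2]$ and $|\xi'-\xi_*|\le\eta/16$. By (7.4) we can choose $\xi_*$ so that $\mathbb S^{\rm can}_\ell(\varphi)\ge c\eta$. Thus the ratios
$$\Lambda_{k,\ell}=\mathbb C_\ell^{\rm can}(\varphi)/\mathbb S_\ell^{\rm can}(\varphi)$$
are bounded in terms of $\delta$.

Consider a pair of earlier ages, an integer center, and a grid interval $I$ of length $\eta/2$. Require that $I\subset[\Delta(-4),\Delta(4)]$ relative to this center, and that the pair be good, with this center, for some offset within $\eta$ of $I$. Choose the three spikes so that $\xi'$ is within $\eta/8$ of $\xi_*$ when $\xi$ is the midpoint of $I$. As $\xi$ moves through $I$, the labels feeding the spikes do not change, and $\xi'-\xi$ is constant.

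Let $\chi$ be a Lipschitz function equal to $0$ below $5$ and to $1$ above $10$. Form the weight
$$\frac{\mathbf 1\{\text{the three spike events occur}\}}{\mathbb P(\text{the three spike events}\mid\text{earlier histories})}\ \mathbf 1_{\mathcal E}\ \varphi\ \chi(\mathcal M).$$
Sum it over centers and intervals, and integrate over the two earlier ages in $k$-units. For a given $\xi$, boundedly many centers and intervals contribute. After multiplication by a small constant, we get a stable function $\psi_k\in[0,1]$.

Condition on the earlier histories and on the spike events. By Section 7.2, integrating the remaining factor against either gain gives the canonical integral of $\varphi\mathbf 1_{\mathcal E}\chi(\mathcal M)$, up to $o(1)$ as $\ell\to-\infty$. We claim that for $\mathbb Q=\mathbb C_\ell^{\rm can}$ or $\mathbb S_\ell^{\rm can}$, the parameters can be chosen so that
$$(1-\delta)\mathbb Q(\varphi)-\delta\,\mathbb S^{\rm can}_\ell(\varphi)\le\mathbb Q\big(\varphi\mathbf 1_{\mathcal E}\chi(\mathcal M)\big)\le\mathbb Q(\varphi).\tag{7.10}$$

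Let $\tilde{\mathcal H}$ be the event $\mathcal H$ after resampling all rings outside $[-R_0,R_0]$. By (7.1) and (AC), the failures of $\mathcal E$, $\mathcal H$ and $\tilde{\mathcal H}$ have arbitrarily small $\mathbb Q$-mass. To apply (AC), note that $\mathcal E$ depends only on early history. The other two failures are bounded by stable functions obtained by slightly lowering their thresholds. The extra independent randomness does not affect the proof of (AC).

On $\mathcal H\cap\tilde{\mathcal H}$, nearly optimal canonical paths stay inside the strip. So the resampling changes the mean canonical gains only negligibly. The resampled canonical experiment is independent of $\mathcal F$. Hence $\mathcal F^c$ removes at most $\delta\mathbb Q(\varphi)$ on this event. Together with (7.3), this proves (7.10).

A stable $g$ can be replaced, on the support of $\psi_k$, by its value at the earlier state and the midpoint of $I$. By (7.1) and (AC), the integrated error vanishes when $\ell\to-\infty$ and then $k\to-\infty$. In this order of limits, (7.10) and (7.5) give
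$$|\mathbb C_\ell(g\psi_k)-\Lambda_{k,\ell}\mathbb S_\ell(g\psi_k)|\le C\delta(1+\Lambda_{k,\ell})\mathbb S_\ell(g\psi_k)+o(1),\tag{7.11}$$
$$\mathbb S_\ell(g\psi_k)\ge c\,\pi_k^\eta(g)-o(1)\ge c_\delta\big(\mathbb S_k(g)-\delta\big)-o(1).\tag{7.12}$$

*Step 2: exhaustion.* Pass to a sequence of scales along which $\Lambda_{k,\ell}$ has an iterated limit $\Lambda$. We choose successively much smaller scales $k_1,k_2,\dots$ in this sequence, and put $\rho_m=\prod_{i\le m}(1-\psi_{k_i})$. After each choice, pass to a further subsequence on which $\mathbb S_\ell(g\rho_m)$ converges, say to $s_m$.

The function $g\rho_m$ is stable. So (7.12) gives $s_{m+1}\le s_m-c_\delta(s_m-\delta)$, with arbitrarily small error. After a bounded number of steps, $s_m\le2\delta$. By (AC), the integral $\mathbb C_\ell(g\rho_m)$ is then small too.

Now write $g=g\rho_m+\sum_{i\le m}g\rho_{i-1}\psi_{k_i}$ and sum (7.11). Along the final subsequence,
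$$\limsup_\ell|\mathbb C_\ell(g)-\Lambda\mathbb S_\ell(g)|\le(1+\Lambda)\,o_\delta(1).$$
The reference experiment bounds $\Lambda$ above and below as $\delta\to0$. Combine this with (7.9). ∎

## 8. Brownian Invariance

We first remove the restriction to records.

**Proposition 8.1.** *The gaps between records are bounded.*

*Proof.* Otherwise, choose records $K_n$ with no record in $(K_n,K_n+n]$. In $0$-units we then have $q_j\le2^{j/6}$ for all $j\ge0$. We contradict this by proving, for large $j$,
$$q_j^2\ge cr_j/j^2,\qquad q_j^2\ge ct_j/r_j.\tag{8.1}$$

For the first bound, use i.i.d. terminal point data of density $\rho=j^2/r_j$, with values uniform in $[0,1]$. Take point masses at $0$ and $x$, where $x$ is uniform in $[1/(20\rho),1/(10\rho)]$. Take $T\in[2t_j,3t_j]$. As in Proposition 3.1, $V(x)=\mathbb E(b_T(x)-b_T(0))^2\le Cq_j^2$. Also, with probability at least $4/5$ the two sources have the same optimal terminal point, with a positive margin.

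Apply Lemma 6.2 at that point. For small $u_0$, we have $Z(T-u_0)=0$ with probability at least $3/4$, for all sufficiently small step sizes. So a cutoff $g$ supported away from $u=0$ has $\mathbb S_\ell$-mass at least $1/4$ per unit of $T$.

The column gain integrated over all times and offsets is $(V(x+r_\ell)-V(x))/2$, and all gains are nonnegative. Averaging (7.8) over $x$ gives $\sigma^2/4\le C\rho q_j^2$.

For the second bound, consider an optimal path for $F_0(2t_j)$. With probability bounded below, it stays in $[-Cr_j,Cr_j]$ and, by (U) at scale $0$, has oscillation at most $Ct_j$. Use cells of size $M\times M$. In half of the time rows, the path moves by at most $C'M$.

Call a cell *ordinary* if two conditions hold. First, paths from it have weight at most $C''M$ in that row. Second, connectors from both ends of the row, within distance $2C'M$, to fixed points near its center cost at most $C''M$. For large $M$ this has probability close to one, independently across rows. There are at most $C^{t_j/M}$ possible sequences of cells. So a union bound shows that a positive fraction of these rows are entered through ordinary cells.

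For each cell $Q$, let $E_Q$ be the increasing event that a path inside $Q$ joins those fixed points with weight at least $4C''M$. It has positive probability, by Lemma 4.4 at a small scale. Conditioning on $E_Q$ can be coupled to add rings only. Doing so raises $F_0$ by at least one whenever $Q$ is one of the cells just counted. Therefore
$$\operatorname{Cov}\Big(F_0(2t_j),\sum_Q\mathbf 1_{E_Q}\Big)\ge ct_j.$$
The sum has variance at most $Ct_jr_j$, and $\operatorname{Var}F_0(2t_j)\le Cq_j^2$. This proves (8.1). ∎

Free scales therefore have bounded gaps. We may now take any sequence $K_n\to\infty$ and take every $\mathsf F_i$ to be the set of free scales. The estimates of Sections 5 and 6, and the second bound in (8.1), hold at every base scale with uniform constants.

By Lemma 5.5, the rescaled $w$ is tight. Let $\mathcal L$ be a subsequential limit, and write $\mathcal L_t$ for a slab of duration $t$. The limit is continuous and stationary, and has independent increments. It satisfies (U), (L) and the composition law. By Lemma 5.2, the rescaled functions $D$ converge to the tilted growth rate of $\mathcal L$, which we again call $D$.

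The limit is also invariant in law under time reversal. To see this, let $K\!f(x)=\max\{f(x)+1,f(x\pm1)\}$. By [30, Section 2], $K$ intertwines ballistic deposition with the forward evolution $A\mapsto AL$. By continuity, $K$ becomes the identity in the limit.

**Proposition 8.2.** *There are $\sigma,\beta>0$ with the following property. Let $X$ be an independent two-sided Brownian motion with variance $\sigma^2$ and drift $p$. Then $\mathcal L_tX$ has the same increments in law as $X$, and*
$$\mathbb E[\mathcal L_tX(0)-X(0)]=tD(p)=\beta p^2t.$$
*Moreover, $q_j\asymp t_j^{1/3}$ and $r_j\asymp t_j^{2/3}$ for $j\in\mathbb Z$, in the limit $n\to\infty$.*

*Proof.* *Zero drift.* Let $b_T$ be the flat evolution. For $x_1<\dots<x_m$, put
$$\Psi(x,h)=\mathbb E\max_i\{h_i+b_T(x_i)-b_T(0)\},$$
averaged over $T$ with a smooth density on $[T_0,2T_0]$. Fix a split of the points into a left and a right group. Let $\partial_x$ and $\partial_h$ move the positions and heights of the right group together.

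Apply (7.8) to a countable dense family of smooth test functions, and telescope in time. The initial terms give $\partial_x\Psi$ and $\frac12\sigma^2\partial_h^2\Psi$, in the sense of distributions. At the terminal time, column insertion has no effect on the maximum. Also, $Z(T)=0$ if $\Delta$ is constant on all nearly optimal sites. By Lemma 6.2 at the scale of $T_0$, this has probability tending to one as $T_0\to\infty$.

By Lemmas 5.5 and 5.6, the profiles $b_T-b_T(0)$ are tight, with uniformly integrable linear bounds. Any limit $X$ as $T_0\to\infty$ has increments whose law is invariant under $\mathcal L$. Its function $\Psi$ satisfies
$$\partial_x\Psi=\tfrac12\sigma^2\partial_h^2\Psi$$
for every split. It is Lipschitz in $h$ and continuous up to coinciding positions. Solve this heat equation in one gap at a time. This shows that $\Psi$ is the same as for Brownian motion of variance $\sigma^2$. The derivatives in $h$ determine the joint law of the increments, so $X$ is that Brownian motion.

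At any scale $j$, Lemma 5.6 bounds the increments of $X$ by order $q_j$. A spike creates an increment of that order with probability bounded below. Hence $q_j^2\asymp\sigma^2r_j$, uniformly in $j$.

*Other drifts.* Give $X$ drift $p$ on $[0,R]$ only, and let $Y=\mathcal L_tX$. By contraction of relative entropy, the increments of $Y$ on $[0,R]$ have entropy at most $p^2R/(2\sigma^2)$ relative to driftless Brownian motion. By (U) and (L), $\mathbb E[Y(R)-Y(0)]=pR+O(1)$. So their entropy relative to Brownian motion with drift $p$ is $O(1)$.

Entropy relative to a product measure is superadditive. Hence some interval of fixed length in $[R/3,2R/3]$ has entropy tending to zero. Locality proves invariance for drift $p$. The mean height grows linearly in $t$. Its rate is $D(p)$, because $X(y)=py+o(|y|)$ and $D$ is continuous.

*The function $D$.* Let $H_M$ be $\mathcal L_{t_j}X(0)-X(0)$ with the maximum restricted to $|y|\le Mr_j$. For $|p|\le\varepsilon_j/2$, (U) and (L) give $\|H_{2M}-H_M\|_2\le Cq_je^{-M^c}$. The $m$th derivative of the Cameron–Martin density on this interval has $L^2$ norm at most $C_m(Mr_j)^{m/2}$. Summing over dyadic $M$ shows that $D$ is smooth, with
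$$|D^{(m)}(p)|\le C_m\,q_jr_j^{m/2}/t_j,\qquad|p|\le\varepsilon_j/2.\tag{8.2}$$

By (4.4), the second bound in (8.1), and $q_j^2\asymp r_j$, we have $D(p)\ge c|p|^3$ near zero. Since $D$ is even, (8.2) forces $c\le D''(0)\le C$. The same argument applies in $j$-units with the same constants. Thus $t_jq_j/r_j^2\asymp1$, which gives the stated scales.

Finally, let $j\to-\infty$ in (8.2) with $m=3$. We find that $D'''=0$ everywhere. ∎

## 9. Identification of the Limit

Rescale space and weight so that $\sigma^2=2$ and $\beta=1/4$. For every $\kappa>0$, the following properties hold outside events negligible in $1/\delta$, on windows of polynomial size.

- **(P1)** We have $\mathcal L_\delta(x,y)\le\delta^{1/3-\kappa}-c\delta^{-1/3}|x-y|$. For $|x-y|\le\delta^{2/3-\kappa}$, we have $\mathcal L_\delta(x,y)\ge-\delta^{1/3-C\kappa}$.
- **(P2)** For small $\kappa$, the entries with $|x-y|\le\delta^{2/3-\kappa}$ on two regions at distance at least $\delta^{0.66}$ are independent, up to negligible total variation error.

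The lower bound in (P1) uses connectors at a smaller scale. For (P2), the corresponding discrete geodesics are confined to disjoint strips, and total variation is lower semicontinuous under weak limits.

The directed landscape has the same properties. The bounds follow from [12, Corollary 10.7]. Property (P2) follows in the same way from the convergence of exponential last passage percolation and its geodesics [13]. Brownian invariance is in [23]. At zero drift the mean growth is both linear in $t$ and proportional to $t^{1/3}$, so it vanishes. Shear invariance then gives the rate $p^2/4$.

**Proposition 9.1.** *The limit $\mathcal L$ is the directed landscape.*

*Proof.* Let $\mathsf W$ be two-sided Wiener measure with Lebesgue-distributed value at zero. For profiles $h,g$ that decrease linearly at infinity, define
$$W(h,g)=\mathsf W(h\le X\le-g).$$
Let $h_0,g_0$ be finite maxima of tent functions. Translate $h_0$ horizontally and vertically by small independent uniform amounts. Let $h=\mathcal D_sh_0$ and $g=g_0\mathcal L_u$ be independent, with $s,u$ bounded. We prove that, uniformly in $s,u$,
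$$\mathbb EW(h,g\mathcal L_\delta)-\mathbb EW(\mathcal D_\delta h,g)=o(\delta).\tag{9.1}$$

Each term is the mass of the event $\{X\ge h,\ Y\le-g\}$. For the first, $X\sim\mathsf W$ and $Y=\mathcal L_\delta X$. For the second, $Y\sim\mathsf W$ and $X=-((-Y)\mathcal D_\delta)$. Up to negligible errors, we may restrict positions to $[-\delta^{-\kappa},\delta^{-\kappa}]$, and the Lebesgue coordinate to a polynomial range.

We may also assume that $h,g,X,Y$ have modulus of continuity $\delta^{-\kappa}|x-y|^{1/2}$ for $\delta\le|x-y|\le1$. For $h$ or $g$ of age $s\le|x-y|^{3/2}$, this follows from (P1) and the Lipschitz initial data. For larger ages, compare with the evolutions of Brownian motions with drifts $\pm\delta^{-\kappa/2}s^{-1/3}$. By (P1), their optimal paths end on either side of ours. Then (2.1) bounds our increments by theirs.

Put $\eta=\delta^{0.3}$, so that $|X-Y|\le\eta/100$.

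*Step 1: a narrow gap.* Suppose that $\min(-g-h)\le\eta$. If the event occurs, the vertical translation of $h_0$ and the Lebesgue coordinate are each confined to an interval of length $C\eta$. Moreover, a maximizer of $h+g$ is within $C\eta$ of optimality for both $h-X$ and $g+X$. The same is then true of a point $x$ in a mesh of spacing $\eta^{2+10\kappa}$.

Given $h,g$, these two events are respectively increasing and decreasing in $X-X(x)$. So they are negatively correlated.

Adding a tent of height $C\eta$ and width $\eta^2$ has bounded Cameron–Martin cost. Hence the probability that $x$ is nearly optimal is at most a constant times the $(1-\kappa)$th power of the probability that the maximizer is within $\eta^2$ of $x$. For $h-X$, the random horizontal translation makes this at most $C\eta^{2-2\kappa}$. For $g+X$, the sum over the mesh is at most $\delta^{-C\kappa}$.

Since $h$ and $g$ are independent, this case contributes at most $\eta^4\delta^{-C\kappa}=o(\delta)$ to each term in (9.1).

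*Step 2: switching between $X$ and $Y$.* Consider the first coupling, and put $\ell=\delta^{0.66}$. Define
$$U_x=Y(x+\ell)-X(x),\qquad U'_x=X(x)-Y(x-\ell).$$
By (P1) and (P2), the variables $Y(y)-X(x)$ for $y\ge x+\ell$ depend only on increments and noise to the right of $x$. The corresponding statement holds on the left, and the two sides are independent. Here and below, equalities and independence hold up to negligible errors.

For $x'-x\ge10\ell$, let $\mathcal Y$ denote the increments of $Y$ on $[x+\ell,x'-\ell]$. The three blocks
$$U'_x,\qquad(U_x,\mathcal Y,U'_{x'}),\qquad U_{x'}$$
are independent. On the other hand, $U'_x+U_x$, $\mathcal Y$ and $U'_{x'}+U_{x'}$ are independent Brownian increments. Expand their mixed conditional moments given $\mathcal Y$ and induct on the degree. We obtain, with negligible $L^1$ errors,
$$\mathbb E[U_x^i(U'_{x'})^j\mid\mathcal Y]=\mathbb EU_x^i\ \mathbb E(U'_{x'})^j.\tag{9.2}$$

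Put $S=X(x')-X(x)$. By (9.2), the joint cumulant of $U_x$ with $m$ copies of $S$ is the $(m+1)$st cumulant of $U_x$. By Cameron–Martin, it is also $2^m$ times the $m$th derivative at zero of the mean of $U_x$ when $X$ has drift $p$ on $[x,x']$.

Take $x'-x=10\ell$. For $|p|\le1$, locality identifies this mean with $\ell p+\delta p^2/4$, up to a negligible error. All its derivatives are polynomially bounded, so interpolation gives the same conclusion for each derivative. The cumulants of $U_x$ are therefore
$$0,\quad2\ell,\quad2\delta,\quad0,\quad0,\ \dots$$
Since $U_x+U'_x$ is Gaussian, those of $U'_x$ are the same with $2\delta$ replaced by $-2\delta$.

Now put $\lambda=\delta^{0.64}$. The jump $Y(x+\lambda)-X(x)$ is a copy of $U$ plus an independent Gaussian of variance $2(\lambda-\ell)$. The jump $X(x'+\lambda)-Y(x')$ has the same form with $U'$. Expand the Gaussian densities in Taylor series to arbitrarily high order. Since $\ell/\lambda$ is a positive power of $\delta$, (9.2) has two consequences, with negligible total variation errors:

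- the two jumps are independent of each other and of the Brownian increments between them;
- their laws are determined by the cumulants above.

Exchanging $(X,Y)$ with $(-Y,-X)$ gives the same conclusions for the second coupling, with the same two jump laws.

*Step 3: a wide gap.* Suppose that $\min(-g-h)>\eta$, and condition on $h,g$. Scan from left to right on a mesh of spacing $\lambda$, initially observing $X$. When the observed $X$ exceeds $-g-\eta/4$, skip one mesh interval and switch to $Y$. When the observed $Y$ falls below $h+\eta/4$, skip one interval and switch to $X$.

All four functions oscillate by $o(\eta)$ on a mesh interval. So the constraint on the unobserved process holds automatically, and both constraints hold on the skipped intervals. Our event is thus a function of the observed process.

By Step 2, this process consists of Brownian pieces and independent jumps, with the same laws for both couplings. We apply Step 2 successively, summing its errors over the polynomially many pairs of switching positions. The two masses differ by a negligible amount. This proves (9.1).

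*Step 4: conclusion.* Sum (9.1) over $t/\delta$ steps, let $\delta\to0$, and remove the random translations by continuity. We obtain $\mathbb EW(h_0,g_0\mathcal L_t)=\mathbb EW(\mathcal D_th_0,g_0)$. The argument also applies with $\mathcal L=\mathcal D$. Hence the measures
$$\mathbb P(\mathcal L_tX\le-g_0)\,\mathsf W(dX)\qquad\text{and}\qquad\mathbb P(\mathcal D_tX\le-g_0)\,\mathsf W(dX)$$
agree on all sets $\{X\ge h_0\}$. These sets form a generating $\pi$-system, have finite mass, and exhaust the space up to a null set. So $\mathcal L_tX$ and $\mathcal D_tX$ have the same law for $\mathsf W$-almost every $X$.

Wiener measure has full support on every compact interval. Continuity and (U) therefore extend the equality to initial data that are finite maxima of narrow wedges.

We now apply the theorem of Dauvergne and Zhang [14, Theorem 1.3]. It concerns random operators, indexed by rational time intervals, that act on finite rational maxima of narrow wedges. Suppose they have KPZ fixed point marginals, are independent on disjoint intervals, are monotone across successive intervals, and commute with adding constants. Then they are given by the variational formula for a directed landscape. We have verified the marginals, and the other hypotheses follow from independent increments and the composition law. Thus $\mathcal L$ has the law of $\mathcal D$. ∎

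## 10. Proof of Theorem 1

Let $\mathfrak h=\sup_y\mathcal D(y,0;0,1)$. Its distribution function is $F_{\rm GOE}(4^{1/3}r)$ [23].

Return to microscopic units. Proposition 8.1 and Lemma 5.1 give $\varepsilon_k\to0$. By (4.4), the convex function $D$ is therefore strictly increasing on $[0,\infty)$. Define $a(T)$ and $b(T)$ by
$$a(T)^2=\frac{\operatorname{Var}f(T,0)}{\operatorname{Var}\mathfrak h},\qquad T\,D\!\left(\frac{2a(T)}{b(T)}\right)=a(T).\tag{10.1}$$

Take any sequence $T_n\to\infty$ and put $K_n=\lfloor\log_2T_n\rfloor$. By Propositions 8.2 and 9.1, along a subsequence there are constants $\alpha,\gamma>0$ such that $w$ converges to $\mathcal D$ when time, space and weight are divided by $T_n$, $\gamma r_{K_n}$ and $\alpha q_{K_n}$.

By (U), the maximum defining the flat height can be restricted to a compact interval with arbitrarily small error probability. By (U) and (L), all its moments are uniformly bounded. Hence $a(T_n)\sim\alpha q_{K_n}$. The rescaled $D$ converges to $p^2/4$, so (10.1) gives $b(T_n)\sim\gamma r_{K_n}$.

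Thus every subsequential limit with the normalization (10.1) is $\mathcal D$. Time reversal gives (i), and maximizing over the seed gives (ii), including convergence of moments.

Finally, apply the same convergence at time $\lambda T_n$. The scale invariance of $\mathcal D$ gives $a(\lambda T_n)/a(T_n)\to\lambda^{1/3}$. Then (10.1) gives $b(\lambda T_n)/b(T_n)\to\lambda^{2/3}$. Since the sequence was arbitrary, both functions are regularly varying with the stated indices. ∎

## References

1. M. Aizenman and A. Burchard. Hölder regularity and dimension bounds for random curves. *Duke Math. J.* 99 (1999).
2. D. Aldous. Weak concentration for first passage percolation times on graphs and general increasing set-valued processes. *ALEA* 13 (2016).
3. K. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. *Ann. Probab.* 25 (1997).
4. S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
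5. R. Basu, C. Hoffman and A. Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. *Comm. Math. Phys.* 389 (2022).
6. R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: concentration and scaling relations (2023); and Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.
7. J. van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. *J. Appl. Probab.* 33 (1996).
8. S. Chatterjee. Existence of stationary ballistic deposition on the infinite lattice. arXiv:2110.10294.
9. S. Chatterjee. Superconcentration in surface growth. *Random Structures Algorithms* 62 (2023).
10. F. Comets, J. Dalmau and S. Saglietti. Scaling limit of the heavy tailed ballistic deposition model with $p$-sticking. *Ann. Probab.* 51 (2023).
11. I. Corwin. Kardar–Parisi–Zhang universality. arXiv:1606.06602.
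12. D. Dauvergne, J. Ortmann and B. Virág. The directed landscape. *Acta Math.* 229 (2022).
13. D. Dauvergne and B. Virág. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.
14. D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
15. H. Duminil-Copin, V. Tassion and A. Teixeira. The box-crossing property for critical two-dimensional oriented percolation. *Probab. Theory Related Fields* 171 (2018).
16. F. Family and T. Vicsek. Scaling of the active zone in the Eden process on percolation networks and the ballistic deposition model. *J. Phys. A* 18 (1985).
17. P. Groisman et al. GUE fluctuations near the axis in one-sided ballistic deposition. Preprint (2025).
18. Y. Gu and J. Quastel. Integration by parts and invariant measure for KPZ. Preprint (2024).
19. C. Janjigian, F. Rassoul-Agha and T. Seppäläinen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.
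20. M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. *Phys. Rev. Lett.* 56 (1986).
21. H. Kesten. The incipient infinite cluster in two-dimensional percolation. *Probab. Theory Related Fields* 73 (1986).
22. T. Liggett. *Interacting Particle Systems.* Springer, 1985.
23. K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. *Acta Math.* 227 (2021).
24. C. Newman. A surface view of first-passage percolation. *Proc. ICM* (1994); and C. Newman and M. Piza, Divergence of shape fluctuations in two dimensions, *Ann. Probab.* 23 (1995).
25. OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint (2026).
26. M. Penrose. Growth and roughness of the interface for ballistic deposition. *J. Stat. Phys.* 131 (2008).
27. M. Penrose and J. Yukich. Limit theory for random sequential packing and deposition. *Ann. Appl. Probab.* 12 (2002).
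28. J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. *J. Amer. Math. Soc.* 36 (2023).
29. T. Seppäläinen. Strong law of large numbers for the interface in ballistic deposition. *Ann. Inst. H. Poincaré Probab. Statist.* 36 (2000).
30. T. Sudijono. A linear variance bound for ballistic deposition. arXiv:2609.24056.
31. M. Vold. A numerical approach to the problem of sediment volume. *J. Colloid Sci.* 14 (1959).
32. The infinitesimal generator of the KPZ fixed point. arXiv:2612.39570.
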